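\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Sums with a Hilbertian summand.]{Uniform and coarse structure of sums with a Hilbertian summand.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every $p\in(1,\infty)$ with $p\neq2$, there are continuum many pairwise non-isomorphic Banach spaces which are uniformly homeomorphic to $\ell_p\oplus\ell_2$. The same holds for $\ell_{p_1}\oplus\ldots\oplus\ell_{p_n}$ and for the sum $T^{p_1}\oplus\ldots\oplus T^{p_n}$ of convexified Tsirelson spaces, whenever $1<p_1<\ldots<p_n<\infty$, $n\geq2$, and one of the exponents is $2$. This settles the case left out by the classification theorems of Johnson--Lindenstrauss--Schechtman, Kalton--Randrianarivony and Braga. As an application to the linear theory, we obtain continuum many complemented subspaces of $L_p$, none of which has an unconditional basis.
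\end{abstract}

\section{Introduction.}

This paper is about how much of the linear structure of a Banach space can be recovered from its uniform or coarse structure. Two Banach spaces $X$ and $Y$ are \emph{uniformly homeomorphic}, in symbols $X\sim Y$, if there is a bijection $f:X\to Y$ such that $f$ and $f^{-1}$ are uniformly continuous. Such a map is also a coarse equivalence, so all the examples below serve in both categories.

W. Johnson, J. Lindenstrauss and G. Schechtman proved that $\ell_p$ is determined by its uniform structure, for $1<p<\infty$ (\cite{JLS}, Theorem 2.1). They also showed that the $p$-convexified Tsirelson space $T^p$ is uniformly homeomorphic to exactly two spaces, $T^p$ and $T^p\oplus\ell_p$, and they treated finite sums whose exponents all lie on one side of $2$. Suppose now that $1<p_1<\ldots<p_n<\infty$ and $2\notin\{p_1,\ldots,p_n\}$. N. Kalton and N. Randrianarivony proved that $\ell_{p_1}\oplus\ldots\oplus\ell_{p_n}$ is determined by its uniform structure (\cite{KR}, Theorem 5.4). B. Braga proved that the spaces uniformly homeomorphic (or coarsely equivalent) to $X=T^{p_1}\oplus\ldots\oplus T^{p_n}$ are, up to isomorphism, the spaces
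\begin{equation}\label{list}
X\oplus\bigoplus_{j\in F}\ell_{p_j},\qquad F\subset\{1,\ldots,n\}
\end{equation}
(\cite{Br}, Theorem 1.7). The following problem remained (see \cite{Br}, Sections 1 and 5, and \cite{GLZ}, Section 3).

\begin{problem}\label{prob}
Do these two theorems hold if $2\in\{p_1,\ldots,p_n\}$? In particular, is $\ell_p\oplus\ell_2$ determined by its uniform structure?
\end{problem}

We solve Problem \ref{prob} for all exponents. The answer is negative, and the number of counterexamples is as large as it can be.

\begin{thm}\label{main}
Let $n\geq2$ and $1<p_1<\ldots<p_n<\infty$, with $2\in\{p_1,\ldots,p_n\}$. Let $X=X^{(1)}\oplus\ldots\oplus X^{(n)}$, where each $X^{(j)}$ is either $\ell_{p_j}$ or $T^{p_j}$. Then there are continuum many pairwise non-isomorphic Banach spaces uniformly homeomorphic to $X$.
\end{thm}

Together with the results quoted above, this gives the exact range of validity of both theorems.

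\begin{cor}
Let $1<p_1<\ldots<p_n<\infty$. The following are equivalent.
\begin{enumerate}[(i)]
\item Either $n=1$ or $2\notin\{p_1,\ldots,p_n\}$.
\item The space $\ell_{p_1}\oplus\ldots\oplus\ell_{p_n}$ is determined by its uniform structure.
\item Every Banach space uniformly homeomorphic to $X=T^{p_1}\oplus\ldots\oplus T^{p_n}$ is isomorphic to one of the spaces \eqref{list}.
\item Fewer than continuum many isomorphism types of Banach spaces are uniformly homeomorphic to $T^{p_1}\oplus\ldots\oplus T^{p_n}$.
\end{enumerate}
\end{cor}

Theorem \ref{main} follows from a more precise statement, in which $X_p$ is Rosenthal's space (see Subsection \ref{rosenthal}).

\begin{thm}\label{family}
Let $p\in(1,\infty)\setminus\{2\}$. There is a family $(Y_\alpha)_{\alpha\in\R}$ of Banach spaces such that $Y_\alpha\cong Y_\alpha\oplus\ell_2$ and
\begin{enumerate}[(i)]
\item each $Y_\alpha$ is uniformly homeomorphic to $\ell_p\oplus\ell_2$,
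\item each $Y_\alpha$ is isomorphic to a complemented subspace of $X_p$, and
\item if $\alpha\neq\alpha'$ and $V$ is a reflexive space with no complemented copy of $\ell_2$, then $Y_\alpha$ is not isomorphic to a complemented subspace of $Y_{\alpha'}\oplus V$.
\end{enumerate}
\end{thm}

This has consequences in the linear theory. J. Bourgain, H. Rosenthal and G. Schechtman constructed $\aleph_1$ pairwise non-isomorphic complemented subspaces of $L_p$ in \cite{BRS}. Johnson and E. Odell proved in \cite{JO} that, for $p>2$, an infinite dimensional complemented subspace of $X_p$ with an unconditional basis is isomorphic to $\ell_p$, $\ell_2$, $\ell_p\oplus\ell_2$ or $X_p$. Section 8 of \cite{HOS} asks whether the basis is needed there, and recalls the question of whether every $\mathcal L_p$-space has an unconditional basis. Both questions have negative answers.

\begin{cor}\label{linear}
Let $p\in(1,\infty)\setminus\{2\}$. Then $X_p$, and hence $L_p$, has continuum many pairwise non-isomorphic complemented subspaces without an unconditional basis.
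\end{cor}

The paper is organized as follows. Section \ref{background} collects the known results that we use. Section \ref{finite} contains the main step, Proposition \ref{key}. It provides a finite dimensional quotient map from an $L_p$-space onto a Hilbert space which has a good nonlinear section and no good linear one, although the associated orthogonal projection is close in $L_2$ to an operator with bounded $L_p$-norm. The gap between nonlinear and linear splittings in $X_p$ was pointed out by D. Alspach (\cite{A}, Remark 1.4), and operators bounded in both norms were the main tool of \cite{JO}. Our random trees build on the independent sums of \cite{Ro} and \cite{BRS}. In Section \ref{spaces}, we define the spaces and tell them apart. In Section \ref{uniform}, we construct the uniform homeomorphisms, by the method of M. Ribe \cite{Ri} in the form given to it by Kalton \cite{K} (see also \cite{BL}, Chapter 13).

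\section{Notation and background.}\label{background}

\subsection{Basic definitions.}
All spaces are real, and $\cong$ denotes linear isomorphism. If $\Omega$ is a probability space and $\mathbb H$ is a Hilbert space, we write $|f|$ for the pointwise norm of $f:\Omega\to\mathbb H$, and $\|f\|_r$ for its norm in $L_r(\Omega;\mathbb H)$.

Let $1<q<\infty$. If $\Omega$ is finite, the Rademacher functions identify $L_q(\Omega;\ell_2^k)$ with a complemented subspace of $L_q(\Omega\times\{-1,1\}^k)$. The constants depend only on $q$, and the embedding and the projection do not depend on $q$. By Pe{\l}czy\'nski's decomposition method \cite{P}, if the identity of $F$ factors through $\ell_q$, then $F\oplus\ell_q\cong\ell_q$, with a constant depending only on $q$ and on the factorization constant. If $F$ is finite dimensional, it is enough that its identity factor through $L_q$.

\subsection{Rosenthal and Tsirelson spaces.}\label{rosenthal}
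For $p>2$ and $w\in(0,1]^\N$, the space $X_{p,w}$ consists of the sequences $x$ with $\|x\|_{\ell_p}+\|(w_ix_i)_i\|_{\ell_2}<\infty$. Rosenthal \cite{Ro} showed that one of these spaces, denoted by $X_p$, is isomorphic to its square, contains complemented copies of all of them (in particular, of $\ell_p$ and $\ell_2$), and is isomorphic to a complemented subspace of $L_p$. For $p<2$, $X_p$ is the dual of $X_{p/(p-1)}$.

For $1<p<\infty$, we only need that $T^p$ is reflexive and contains no copy of $\ell_2$ (see \cite{CS}), and that $T^p\sim T^p\oplus\ell_p$ (\cite{JLS}, Proposition 5.7).

\subsection{Two inequalities.}
If $\rho>1$ and $\zeta_1,\ldots,\zeta_k$ are independent nonnegative random variables, then Rosenthal's inequality \cite{Ro} states that
\begin{equation}\label{rosineq}
\E\Big(\sum_i\zeta_i\Big)^\rho\leq C_\rho\Big(\Big(\sum_i\E\zeta_i\Big)^\rho+\sum_i\E\zeta_i^\rho\Big).
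\end{equation}
Bourgain's theorem \cite{Bo} implies that, for $r>2$, there is $C_r$ with the following property. Among the $m=2^k$ characters of $\{-1,1\}^k$, there are at least $m^{2/r}$ on whose span $\|h\|_r\leq C_r\|h\|_2$, with respect to the uniform probability.

\subsection{Homogeneous maps.}
We use a variant of the terminology of \cite{K}. A map $\phi$ between Banach spaces is \emph{homogeneous} if $\phi(tx)=t\phi(x)$, for all $t\geq0$. It has \emph{type $(L,\delta)$} if
$$\|\phi(x)-\phi(y)\|\leq L\|x-y\|+\delta\max\{\|x\|,\|y\|\},$$
for all $x,y$. It is \emph{regular} if, for every $\delta>0$, it has type $(L_\delta,\delta)$ for some $L_\delta$. Continuous homogeneous maps on finite dimensional spaces are regular. An \emph{$(L,\delta)$-equivalence} is a homogeneous bijection $\phi$ such that $\phi$ and $\phi^{-1}$ are regular and of type $(L,\delta)$.

\section{Almost projections without linear liftings.}\label{finite}

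This section is devoted to the following result.

\begin{prop}\label{key}
Let $2<p<\infty$. There is $K>0$ such that, for every $\eps>0$, there are a finite probability space $\Omega$, a finite dimensional Hilbert space $\mathbb H$, a subspace $H$ of $E=L_p(\Omega;\mathbb H)$, and an operator $S$ on $E$ with the following properties. Here $\Pi$ is the orthogonal projection onto $H$.
\begin{enumerate}[(a)]
\item $\|S\|_{p\to p}\leq K$ and $\|S-\Pi\|_{2\to2}\leq\eps$.
\item If $R:H\to E$ is linear and $\Pi R=\Id_H$, then $\|R\|_{2\to p}\geq1/\eps$.
\item There is $L\geq1$ such that, for all $h\in H$,
$$\|h\|_p\leq L\|h\|_2\quad\text{and}\quad\big\|h\one_{\{|h|>2\|h\|_2\}}\big\|_2\leq(\eps/L)\|h\|_2.$$
\end{enumerate}
\end{prop}

The norm of $E$ will imitate a weighted sum of $J$ nested mixed norms. The last weight is huge, and this gives (b). The operator $S$ estimates each of the mixed norms by an earlier one with a comparable weight, and this gives (a).

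Put $u=p/2$. Given a large integer $D$, let $J=\lceil D^u\rceil>2D$, and
$$w_0=1,\qquad w_j=D^{-1}e^{j/D}\quad(1\leq j\leq J).$$
Notice that $w_J\to\infty$ as $D\to\infty$, and that $J\leq2D^{p-1}$. After $D$, we choose a large integer $n$, and then a large group $G$. Throughout this section, $C$ denotes constants depending only on $p$, and $C_*$ denotes constants depending only on $p$ and $D$.

\subsection{Mixed norms.}

Let $G=\{-1,1\}^k$, and let $\nu$ be the measure giving mass $\beta$ to each point of $G$. For a subspace $H_1\subset L_2(\nu)$, let $s_r$ be the norm of the inclusion of $H_1$ into $L_r(\nu)$.

\begin{lemma}\label{gadget}
One can choose $\beta=\beta(k)$ and $H_1=H_1(k)$, spanned by characters, so that $s_p=1$, while $\beta\to0$ and $s_r\to0$ as $k\to\infty$, for each $r\in(2,p)$.
\end{lemma}

\begin{proof}
Fix $r_0\in(2,p)$, let $m=2^k$, and let $H_1$ be given by Bourgain's theorem for $r_0$. Let $\lambda$ be the maximum of $\|h\|_p/\|h\|_2$ on $H_1$, for the uniform probability. Testing on the sum of the chosen characters gives $\lambda\geq m^{1/r_0-1/p}\to\infty$. Define $b$ by $b^{1/2-1/p}=\lambda$, and let $\beta=b/m$. Then $s_p=1$ and $s_{r_0}\leq Cb^{1/r_0-1/2}\to0$. As $s_2=s_p=1$, H\"older's inequality gives $s_r\to0$ for all $r\in(2,p)$. Finally, $1=s_p\leq\beta^{1/p-1/r_0}s_{r_0}$, so $\beta\to0$.
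\end{proof}

Write $[n]=\{1,\ldots,n\}$. For $z:G^n\to\R$ and $A\subset[n]$, let $|z|_A$ be the function on $G^A$ obtained by taking the $L_2$-norm of $z$ in the variables outside $A$. All integrals over powers of $G$ are with respect to powers of $\nu$. For $A\subset A'$, define
$$\|z\|_A=\big\||z|_A\big\|_{L_p(G^A)},\qquad
\|z\|_{A,A';r}=\Big\|\big\||z|_{A'}\big\|_{L_r(G^{A'\setminus A})}\Big\|_{L_p(G^A)}.$$
So $\|z\|_\emptyset=\|z\|_2$. For $B\subset[n]$, let $P_B$ be the operator which applies the orthogonal projection $\Pi_1$ onto $H_1$ in every variable \emph{outside} $B$.

\begin{lemma}\label{mixed}
Let $y=P_Bz$.
\begin{enumerate}[(i)]
\item If $A\cap B\subset F\subset A$, then $\||y|_A\|_{L_p(G^{A\setminus F})}\leq|y|_F$ pointwise. If $F\subset B$, then $|y|_F\leq|z|_F$ pointwise. In particular, $\|y\|_A\leq\|z\|_{A\cap B}$.
\item If $2<r<p$, $A\subset A'$, and $A'\setminus A\not\subset B$, then
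$$\|y\|_{A,A';r}\leq s_r\max\{\|z\|_{A\cap B},\|z\|_{A'\cap B}\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Minkowski's inequality, the estimate $\|h\|_r\leq s_r\|h\|_2$ extends to Hilbert space valued functions with coordinates in $H_1$. Applying it with $r=p$ to one variable of $A\setminus F$ at a time gives the first assertion. The second holds because $P_B$ is an orthogonal projection in the variables outside $F$.

For (ii), first turn the $L_r$-norm into an $L_2$-norm in each variable of $(A'\setminus A)\setminus B$. Each step gains a factor $s_r\leq1$. For each variable of $A\setminus B$, move its $L_p$-norm inside the $L_r$-norm by Minkowski's inequality, and then turn it into an $L_2$-norm. We obtain $\|y\|_{A,A';r}\leq s_r\|z\|_{A\cap B,A'\cap B;r}$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Random flags.}

Let $\mu$ be the probability on $\{1,\ldots,J\}$ with $\mu(j)$ proportional to $2^j$. A vector of \emph{labels} $v\in\{1,\ldots,J\}^n$ determines the sets $I_j(v)=\{i\mid v_i\leq j\}$. Thus $I_j(v)=\emptyset$ for $j\leq0$, and $I_J(v)=[n]$.

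Let $v$ have law $\mu^n$, and let $\alpha_1,\ldots,\alpha_n\in\{0,1,\ldots\}$ be independent of each other and of $v$, with $\Pb(\alpha_i\geq d)=2^{-d}$. For $D<d\leq2D$, put
$$B_d=\{i\mid\alpha_i\geq d\text{ and }v_i>d\}.$$
These sets decrease with $d$. Define $v^d_i=v_i-d$ for $i\in B_d$. For $i\notin B_d$, draw $v_i^d$ independently from $\mu$ conditioned on $\{J-d+1,\ldots,J\}$. As $2^{-d}\mu(j+d)=\mu(j)$, the vector $v^d$ has law $\mu^n$. Moreover,
\begin{equation}\label{shift}
I_j(v)\cap B_d=I_{j-d}(v^d)\qquad(j\leq J).
\end{equation}

Let $\mathcal Z=L_2(\mu^n;L_2(G^n))$, and let $P$ be its orthogonal projection onto the constant functions with values in $H_1^{\otimes n}$. Define
$$(U_dz)(v)=\E\big[P_{B_d}z(v^d)\mid v\big].$$

\begin{lemma}\label{gap}
For large $D$, we have $\|U_d-P\|\leq3\cdot2^{-d/2}$.
\end{lemma}

\begin{proof}
Both operators are $n$-th tensor powers of the operators for $n=1$, and $U_dP=PU_d=P$. So we may assume that $n=1$, and consider only $z$ with $\Pi_1\E z=0$. We have
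$$(U_dz)(j)=2^{-d}\one_{\{j>d\}}z(j-d)+\theta_j\Pi_1\bar z,$$
where $0\leq\theta_j\leq1$ and $\bar z$ is the conditional mean of $z$ on $\{J-d+1,\ldots,J\}$. The first term has norm at most $2^{-d/2}\|z\|$. Since $\mu(\{1,\ldots,J-d\})\leq2^{-d}$ and $\Pi_1\E z=0$, we also have $\|\Pi_1\bar z\|\leq2\cdot2^{-d/2}\|z\|$.
\end{proof}

Let $\mathcal G_0$ be the event that, for all $1\leq j\leq J$ and $0\leq a\leq2D$, some $i$ satisfies $(v_i,\alpha_i)=(j,a)$. Given $\eta\in(0,1)$, choose $n$ so large that $\mathcal V=\{v\mid\Pb(\mathcal G_0\mid v)\geq1-\eta\}$ has measure at least $1-\eta$. Let $\mathcal G=\mathcal G_0\cap\{v\in\mathcal V\}$, and define
$$(Uz)(v)=\E\Big[\one_{\mathcal G}\,\frac1D\sum_{d=D+1}^{2D}P_{B_d}z(v^d)\ \Big|\ v\Big].$$
Let $\bar U$ be the average of the $U_d$'s. The Cauchy--Schwarz inequality gives $\|\one_{\mathcal V}(U-\bar U)\|\leq\sqrt\eta$. Also, $\|\one_{\mathcal V^c}P\|\leq\sqrt\eta$ and $\one_{\mathcal V^c}U=0$. Hence,
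\begin{equation}\label{UP}
\|U-P\|\leq3\cdot2^{-D/2}+2\sqrt\eta.
\end{equation}

\subsection{Random trees.}

Fix $v$, and write $I_j=I_j(v)$. Consider the tree whose $j$-th level is a copy of $G^{I_j}$, for $0\leq j\leq J$, the parent of a node being its restriction. Its leaves are the points of $G^n$. Put
$$\pi_j=\min\{1,w_j^{-1/(u-1)}\beta^{|I_j|}\}.$$
Then $1=\pi_0\geq\pi_1\geq\ldots\geq\pi_J$. We take $\beta$ so small that the minimum is attained by the second term whenever $I_j\neq\emptyset$. Select each node of level $j\geq1$ independently, with probability $\pi_j/\pi_{j-1}$. A node is \emph{alive} if it and all its ancestors other than the root are selected. A node $c$ of level $j$ is alive with probability $\pi(c)=\pi_j$.

For $z:G^n\to\R$, define a random vector in $\mathbb H=\ell_2(G^n)$ by
$$\iota_vz=(\beta^n/\pi_J)^{1/2}\big(z(x)\one_{\{x\text{ is alive}\}}\big)_{x\in G^n}.$$
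The map $\iota_v$ is an isometry for the $L_2$-norms. For a node $c$ of level $j$, put
$$a_c=a_c(z)=\frac1{\pi(c)}\sum_{x\text{ leaf below }c}\beta^nz(x)^2=t_j|z|_{I_j}(c)^2,\qquad t_j=\beta^{|I_j|}/\pi_j.$$
We have $C_*^{-1}\leq t_j\leq C_*$ and
\begin{equation}\label{level}
\sum_{c\text{ of level }j}\pi(c)a_c^u=t_j^{u-1}\|z\|_{I_j}^p,\qquad\text{where }t_j^{u-1}=w_j\text{ if }I_j\neq\emptyset\text{ or }j=0.
\end{equation}

\begin{lemma}\label{upper}
Let $M=|\iota_vz|^2$.
\begin{enumerate}[(i)]
\item If $1<\rho\leq2$, then $\E M^\rho\leq\sum_c\pi(c)a_c^\rho$.
\item If $u>2$, then $\E M^u\leq C\sum_c\pi(c)a_c^u+C_*\sum_{0\leq i<j\leq J}\|z\|_{I_i,I_j;p-2}^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_i\zeta_i$ be a sum of independent nonnegative variables, and let $\Sigma_i=\Sigma-\zeta_i$. Then $\E\Sigma^\rho=\sum_i\E\zeta_i(\zeta_i+\Sigma_i)^{\rho-1}$. For $\rho\leq2$, subadditivity and concavity give
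\begin{equation}\label{step1}
\E\Sigma^\rho\leq\sum_i\E\zeta_i^\rho+(\E\Sigma)^\rho.
\end{equation}
For $u>2$, we use $(x+s)^{u-1}\leq x^{u-1}+C(x^{u-2}s+s^{u-1})$, then \eqref{rosineq} with exponent $u-1$, and then Young's inequality. This gives
\begin{equation}\label{step2}
\E\Sigma^u\leq\sum_i\E\zeta_i^u+C(\E\Sigma)^u+C\Big(\sum_i\E\zeta_i^{u-1}\Big)^{u/(u-1)}.
\end{equation}
The coefficient $1$ in front of the first sum is essential.

Let $M_x=a_x$ for a leaf $x$. For any other node $c$, let $M_c$ be the sum of the $M_{c'}$ over the selected children $c'$ of $c$. This is a sum of independent terms, $\E M_c=a_c$, and $M$ is the variable at the root. Apply \eqref{step1} or \eqref{step2} to $M_c$, multiply by $\pi(c)$, and sum over all non-leaves $c$. The terms $\pi(c)\E M_c^\rho$ (resp. $\pi(c)\E M_c^u$) telescope. This proves (i), and it proves (ii) with the error term
$$C\sum_c\pi(c)\Big(\sum_{c'\text{ child of }c}\frac{\pi(c')}{\pi(c)}\E M_{c'}^{u-1}\Big)^{u/(u-1)}.$$
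Iterating \eqref{rosineq}, the inner sum is at most $C_*\sum_{c''}\frac{\pi(c'')}{\pi(c)}a_{c''}^{u-1}$, where $c''$ runs over the proper descendants of $c$. Sorting by the levels $i$ of $c$ and $j$ of $c''$ gives (ii).
\end{proof}

Given $z$, call a node $c$ other than the root a \emph{record} if $a_c>2a_{c'}$ for all proper ancestors $c'$ of $c$.

\begin{lemma}\label{lower}
Let $f$ be an $\mathbb H$-valued function of the selections, and let $z=\iota_v^*f$. Then, for each $j$,
$$\sum_{c\text{ of level }j}\pi(c)a_c^u\leq\E|f|^p,\qquad\text{and}\qquad\sum_{c\text{ record}}\pi(c)a_c^u\leq C\,\E|f|^p.$$
\end{lemma}

\begin{proof}
Let $m_c$ be the sum of $f(x)^2$ over the alive leaves $x$ below $c$. It vanishes unless $c$ is alive, and $\sum_{c\in\mathcal A}m_c\leq|f|^2$ for every antichain $\mathcal A$. As $z(x)=(\beta^n\pi_J)^{-1/2}\E[f(x)\one_{\{x\text{ is alive}\}}]$, the Cauchy--Schwarz inequality gives $\pi(c)a_c\leq\E m_c$. By H\"older's inequality, $\pi(c)a_c^u\leq\E m_c^u$, and the first estimate follows.

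If $a_c>\lambda$, then $\E[m_c\one_{\{|f|^2\leq\lambda/2\}}]\leq\pi(c)a_c/2$, so $\pi(c)a_c\leq2\E[m_c\one_{\{|f|^2>\lambda/2\}}]$. The records with $\lambda<a_c\leq2\lambda$ form an antichain. So they contribute at most
$$2(2\lambda)^{u-1}\E\big[|f|^2\one_{\{|f|^2>\lambda/2\}}\big]$$
to the second sum. Now add over $\lambda=2^l$, $l\in\mathbb Z$.
\end{proof}

\subsection{The main estimate.}

\begin{lemma}\label{estimate}
Suppose $G$ is large enough, and fix an outcome in $\mathcal G$. For $D<d\leq2D$, let $f_d$ be an $\mathbb H$-valued function of the selections in the tree of $v^d$, and let $z_d=\iota_{v^d}^*f_d$. Put $y=\frac1D\sum_dP_{B_d}z_d$ and $\Phi=\frac1D\sum_d\E|f_d|^p$. Then $\E|\iota_vy|^p\leq C\Phi$.
\end{lemma}

\begin{proof}
Write $I_j=I_j(v)$. On $\mathcal G$, the sets $I_j$ ($1\leq j\leq J$) and $I_k(v^d)$ ($1\leq k\leq J-d$) are nonempty. By \eqref{level} and Lemma \ref{lower},
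\begin{equation}\label{single}
w_k\|z_d\|^p_{I_k(v^d)}\leq\E|f_d|^p\qquad(0\leq k\leq J-d).
\end{equation}
In particular, all these norms are at most $C_*\Phi^{1/p}$.

If $i<j$, then $I_j\setminus I_i$ contains an index $l$ with $\alpha_l=0$, which belongs to no $B_d$. So, if $p>4$, Lemma \ref{mixed}(ii) and \eqref{shift} give $\|y\|^p_{I_i,I_j;p-2}\leq C_*s_{p-2}\Phi$. By Lemmas \ref{gadget} and \ref{upper}, it is therefore enough, for every $p>2$, to prove
\begin{equation}\label{goal}
\sum_{j=0}^Jw_j\|y\|_{I_j}^p\leq C\Phi.
\end{equation}

For $d<j$, write $z_d=z'_{d,j}+z''_{d,j}$, where $z'_{d,j}$ is the restriction of $z_d$ to the leaves below the records of level $j-d$ in the tree of $v^d$. For each $j$, we split $y$ into three parts:
$$y=\frac1D\sum_{d\geq j}P_{B_d}z_d+\frac1D\sum_{d<j}P_{B_d}z'_{d,j}+\frac1D\sum_{d<j}P_{B_d}z''_{d,j}.$$
If $d\geq j$, then $\|P_{B_d}z_d\|_{I_j}\leq\|z_d\|_2$. As $\sum_{j\leq2D}w_j\leq C$, the first part contributes at most $C\Phi$ to \eqref{goal}. For the second part, we use convexity, Lemma \ref{mixed}(i), \eqref{shift}, and $w_j\leq e^2w_{j-d}$. Its contribution is at most
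$$\frac{e^2}D\sum_d\sum_{j>d}w_{j-d}\|z'_{d,j}\|^p_{I_{j-d}(v^d)}\leq C\Phi,$$
by the estimate for records in Lemma \ref{lower}.

For the third part, fix $j$ and let $y_d=P_{B_d}z''_{d,j}$, for $d<j$. Fix $r$ with $\max\{2,u\}<r<p$.

\medskip\noindent\textbf{Claim:} If $d<d'<j$, then $\int_{G^{I_j}}(|y_d|_{I_j}|y_{d'}|_{I_j})^u\leq C_*s_r^u\Phi$.\medskip

Let $F=I_j\cap B_d=I_{j-d}(v^d)$. As $B_{d'}\subset B_d$, the set $I_j\setminus F$ meets neither $B_d$ nor $B_{d'}$. By the Cauchy--Schwarz inequality and Lemma \ref{mixed}(i), the integral is at most
$$\int_{G^F}\big(|z''_{d,j}|_F\,|y_{d'}|_F\big)^u.$$
For $0\leq i<j-d$, let $F_i=I_i(v^d)$. A point of $G^F$ where $z''_{d,j}$ is not identically zero is not a record. So it satisfies $|z_d|_F\leq C_*|z_d|_{F_i}$ for some such $i$. Let $g_i$ be the restriction of $|z_d|_F$ to the points where this inequality holds.

Fix the variables in $F_i$. In the remaining variables, $g_i$ has both $L_2$-norm and $L_\infty$-norm at most $C_*|z_d|_{F_i}$. The same then holds for its $L_{\tilde r}$-norm, where $1/r+1/\tilde r=1/u$. H\"older's inequality in $G^{F\setminus F_i}$, followed by the Cauchy--Schwarz inequality in $G^{F_i}$, gives
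$$\int_{G^F}(g_i|y_{d'}|_F)^u\leq C_*\|z_d\|_{F_i}^u\|y_{d'}\|_{F_i,F;r}^u.$$
The set $F\setminus F_i$ contains an index $l$ with $(v_l,\alpha_l)=(j,d)$, and $l\notin B_{d'}$. Also, $F\cap B_{d'}=I_{j-d'}(v^{d'})$ and $F_i\cap B_{d'}=I_{i+d-d'}(v^{d'})$. So Lemma \ref{mixed}(ii) and \eqref{single} give $\|y_{d'}\|_{F_i,F;r}\leq C_*s_r\Phi^{1/p}$. Summing over $i$ proves the claim.

\medskip
If $x_1\geq x_2\geq\ldots\geq x_D\geq0$, then $\sum_lx_l\leq x_1+D\sqrt{x_1x_2}$. Hence, the claim and \eqref{single} give
$$w_j\Big\|\frac1D\sum_{d<j}y_d\Big\|_{I_j}^p\leq\frac{2^p}{D^p}\sum_{d<j}w_j\|y_d\|_{I_j}^p+C_*s_r^u\Phi\leq(CD^{1-p}+C_*s_r^u)\Phi.$$
As $J\leq2D^{p-1}$ and $s_r\to0$, summing over $j$ completes the proof of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\Omega$ be the probability space of pairs consisting of $v$ and the selections in its tree. The maps $\iota_v$ define an isometry $\iota:\mathcal Z\to L_2(\Omega;\mathbb H)$. We view $H_1^{\otimes n}$ as the range of $P$, and put
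$$H=\iota(H_1^{\otimes n}),\qquad\Pi=\iota P\iota^*,\qquad S=\iota U\iota^*.$$
First choose $D$ so that $3\cdot2^{-D/2}\leq\eps/2$ and $w_J^{1/p}\geq1/\eps$. Then choose $\eta$ small, then $n$, and then $G$.

(a) The $L_2$-estimate follows from \eqref{UP}. For $f\in E$, apply Lemma \ref{estimate} with $f_d=f(v^d,\cdot)$. By Jensen's inequality, and as each $v^d$ has law $\mu^n$, we get $\|Sf\|_p^p\leq C\|f\|_p^p$.

(b) For $h\in H_1^{\otimes n}$, let $\bar Rh=\int(\iota^*R\iota h)(v)\,d\mu^n(v)$. Then $P_\emptyset\bar Rh=h$. By Lemma \ref{lower} with $j=J$,
$$\|\bar Rh\|_{L_p(G^n)}\leq w_J^{-1/p}\|R\|_{2\to p}\|h\|_2.$$
Average $\bar R$ over conjugation by the translations of $G^n$. The average satisfies the same two relations and sends each character in $H_1^{\otimes n}$ to a multiple of itself. So it is the inclusion of $H_1^{\otimes n}$ into $L_p(G^n)$. Testing on $h_1^{\otimes n}$, where $h_1$ attains $s_p=1$, gives $\|R\|_{2\to p}\geq w_J^{1/p}$.

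(c) Let $h\in H_1^{\otimes n}$ with $\|h\|_2=1$. By the proof of Lemma \ref{mixed}, all its mixed norms with $2\leq r\leq p$ are at most $1$. So Lemma \ref{upper} gives $\|\iota h\|_p\leq L$, where $L\geq1$ depends only on $p$ and $D$.

Fix $1<\rho<\min\{2,u\}$ and $v\in\mathcal V$, so that $I_1(v)\neq\emptyset$. Let $M=|\iota_vh|^2$. Then $\E M=1$, and Lemmas \ref{upper}(i) and \ref{mixed}(ii) give
$$\E M^\rho\leq1+C_*\sum_{j\geq1}\|h\|_{\emptyset,I_j;2\rho}^{2\rho}\leq1+C_*s_{2\rho}.$$
As $t\one_{\{t>4\}}\leq C(t^\rho-1-\rho(t-1))$ for $t\geq0$, we get $\E[M\one_{\{M>4\}}]\leq C_*s_{2\rho}$. Therefore,
$$\big\|\iota h\,\one_{\{|\iota h|>2\}}\big\|_2^2\leq\eta+C_*s_{2\rho},$$
and this is at most $(\eps/L)^2$ if $\eta$ is small and $G$ is large.
\end{proof}

\section{The spaces and their linear structure.}\label{spaces}

In this section and the next, $p>2$ and $p'=p/(p-1)$. The space $H$ always carries the $L_2$-norm. We identify $E^*$ with $L_{p'}(\Omega;\mathbb H)$.

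\begin{lemma}\label{sections}
Let $E$, $H$ and $\Pi$ be given by Proposition \ref{key}, with $\eps\leq1/2$. Below, $C$ is an absolute constant.
\begin{enumerate}[(i)]
\item There is a continuous homogeneous map $\sigma:H\to E$, of type $(4,C\eps^{2/p})$, such that $\Pi\sigma(h)=h$ and $\|\sigma(h)\|_p\leq3\|h\|_2$.
\item There is a continuous homogeneous map $\kappa:E^*\to H$, of type $(2,C\eps^{(p'-1)/2})$, such that $\kappa(f+h)=\kappa(f)+h$ for all $h\in H$.
\item If $F\subset H$ has dimension $d$ and $\eps\leq5^{-d}$, there is a linear map $R:F\to E$ with $\Pi R=\Id_F$ and $\|R\|\leq5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_\lambda$ be the radial retraction of $\mathbb H$ onto its ball of radius $\lambda$. It is $1$-Lipschitz both in the point and in $\lambda$.

(i) Let $\tilde h=\tau_{2\|h\|_2}\circ h$ and $\sigma(h)=\tilde h+\Pi(h-\tilde h)$. By (c), the second term has $L_p$-norm at most $\eps\|h\|_2$. For $g,h\in H$, we have $|\tilde g-\tilde h|\leq4\|g-h\|_2$ on the set $\{|g-h|\leq2\|g-h\|_2\}$. The complement of this set has probability at most $\eps^2$, and there $|\tilde g-\tilde h|\leq4\max\{\|g\|_2,\|h\|_2\}$. This gives (i).

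(ii) By (c) and duality, every $g$ satisfies
\begin{equation}\label{dual}
\|\Pi g\|_2\leq2\|g\|_1+\eps\|g\|_2.
\end{equation}
In particular, $\|h\|_2\leq4\|h\|_1$ on $H$. Write $f=h_f+a_f$, where $h_f$ is the point of $H$ nearest to $f$ in $L_{p'}$. Then $\|a_f\|_{p'}\leq\|f\|_{p'}$ and $\|h_f\|_2\leq8\|f\|_{p'}$. Put
$$\tilde a_f=\tau_{\eps^{-1/2}\|a_f\|_{p'}}\circ a_f,\qquad\kappa(f)=h_f+\Pi\tilde a_f.$$
This map is continuous and homogeneous, and it commutes with translations by $H$. Chebyshev's inequality gives $\|a_f-\tilde a_f\|_1\leq\eps^{(p'-1)/2}\|f\|_{p'}$. If $f,f'$ are in the unit ball, then $g=h_f+\tilde a_f-h_{f'}-\tilde a_{f'}$ satisfies
$$\|g\|_1\leq\|f-f'\|_{p'}+2\eps^{(p'-1)/2},\qquad\|g\|_2\leq16+2\eps^{-1/2}.$$
As $\kappa(f)-\kappa(f')=\Pi g$, the result follows from \eqref{dual}.

(iii) Take a $1/2$-net of the unit sphere of $F$ with at most $5^d$ points, and let $A\subset\Omega$ be the set where all of them have norm at most $2$. Then $|h|\leq4\|h\|_2$ on $A$, for all $h\in F$. By (c), $\Pb(A^c)\leq5^d(\eps/2L)^2$, and so $\|h\one_{A^c}\|_2\leq(5^{d/2}+1)(\eps/L)\|h\|_2$. Take $Rh=h\one_A+\Pi(h\one_{A^c})$.
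\end{proof}

Apply Proposition \ref{key} successively to obtain $E_k,H_k,\Pi_k,S_k$, for $k\in\N$. We take $\eps_k\leq5^{-k-d_k}$, where $d_k=\sum_{l<k}\dim E_l$, and so small that the maps $\sigma_k$ and $\kappa_k$ of Lemma \ref{sections} have type $(4,4^{-k})$. For an infinite set $N\subset\N$, let $Z_N$ be the space of sequences $f=(f_k)_{k\in N}$, with $f_k\in E_k$, such that
$$\|f\|=\Big(\sum_{k\in N}\|f_k\|_p^p\Big)^{1/p}+\Big(\sum_{k\in N}\|\Pi_kf_k\|_2^2\Big)^{1/2}<\infty.$$
Write $\mathcal E=(\oplus_{k\in N}E_k)_{\ell_p}\cong\ell_p$ and $\mathcal H_r=(\oplus_{k\in N}H_k)_{\ell_r}$. Define $Q_N:Z_N\to\mathcal H_2$ by $Q_Nf=(\Pi_kf_k)_k$.

\begin{prop}\label{complemented}
$Z_N$ is isomorphic to a complemented subspace of $X_p$.
\end{prop}

\begin{proof}
Let $W$ be the space of those $a\in\mathcal E$ with $\sum_k\|a_k\|_2^2<\infty$, with the sum of the two norms. The Rademacher functions identify $W$ with a complemented subspace of some $X_{p,w}$. So it is enough to factor the identity of $Z_N$ through $W\oplus\mathcal E$. Consider
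$$f\mapsto\big((S_kf_k)_k,f\big)\qquad\text{and}\qquad(a,b)\mapsto(a_k+b_k-S_kb_k)_k.$$
Their composition is the identity. Both are bounded, because $\|S_k\|_{p\to p}\leq K$, $\sum_k\eps_k^2<\infty$, and
$$\|S_kf_k\|_2\leq\|\Pi_kf_k\|_2+\eps_k\|f_k\|_p,\qquad\|\Pi_k(b_k-S_kb_k)\|_2\leq\eps_k\|b_k\|_p.\qedhere$$
\end{proof}

\begin{prop}\label{incomparable}
Let $N,N'\subset\N$ be infinite, with $N\setminus N'$ infinite, and let $V$ have no complemented copy of $\ell_2$. Then $Z_N$ is not isomorphic to a complemented subspace of $Z_{N'}\oplus\ell_2\oplus\ell_p\oplus V$.
\end{prop}

\begin{proof}
Otherwise, the identity of $Z_N$ is a sum of four operators, one factoring through each summand. We estimate them on $E_k$, as $k\to\infty$ in $N\setminus N'$. Constants $C$ do not depend on $k$.

Let $\Theta$ be the term which factors through $V$, or the one which factors through $\ell_p$. Then $\|Q_N\Theta|_{E_k}\|\to0$. Indeed, normalized vectors taken from distinct $E_k$'s satisfy an upper $\ell_2$-estimate. So, if this failed, there would be an operator $\Gamma:\ell_2\to Z_N$ such that $Q_N\Theta\Gamma$ is a noncompact operator between Hilbert spaces. The identity of $\ell_2$ would then factor through $V$ or through $\ell_p$.

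Let $BA$ be the term which factors through $Z_{N'}$. Write $A|_{E_k}=A_<+A_>$, according to the blocks with index $l<k$ and $l>k$. The operator $A_<$ has rank at most $d_k$, so it factors through a Hilbert space with constant $C\sqrt{d_k}$. For $l>k$, the $l$-th coordinates of $Q_{N'}A_>(E_k)$ form a subspace $F_l\subset H_l$ of dimension at most $d_l$. By Lemma \ref{sections}(iii), there is an operator $R:(\oplus_{l>k}F_l)_{\ell_2}\to Z_{N'}$ with $\|R\|\leq6$ and $Q_{N'}R=\Id$. Thus,
$$A_>=RQ_{N'}A_>+A_0,$$
where the first term factors through a Hilbert space with constant $C$, and $A_0$ has norm at most $C$ and takes values in $(\oplus_{l\in N',\,l>k}\ker\Pi_l)_{\ell_p}$. The norm of $Q_NB$ on this space tends to $0$ with $k$. Otherwise, a gliding hump argument would give a noncompact operator from $\ell_p$ to $\ell_2$.

Collecting the terms and projecting onto $E_k$, we obtain, for large $k\in N\setminus N'$, a Hilbert space $\mathcal K$ and operators $A_k:E_k\to\mathcal K$ and $B_k:\mathcal K\to E_k$ such that
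$$\|A_k\|\leq1,\qquad\|B_k\|\leq C(1+\sqrt{d_k}),\qquad\|\Pi_k-\Pi_kB_kA_k\|_{E_k\to H_k}\leq1/6.$$
For $h\in H_k$, the vector $x=A_k\sigma_k(h)$ satisfies $\|x\|\leq3\|h\|_2$ and $\|\Pi_kB_kx-h\|_2\leq\|h\|_2/2$. By iteration, $h$ has a preimage under $\Pi_kB_k$ of norm at most $6\|h\|_2$. As $\mathcal K$ is a Hilbert space, $\Pi_kB_k$ has a \emph{linear} right inverse of norm at most $6$. Composing it with $B_k$, Proposition \ref{key}(b) gives $5^{k+d_k}\leq6C(1+\sqrt{d_k})$, which fails for large $k$.
\end{proof}

\section{Uniform homeomorphisms.}\label{uniform}

The next lemma glues maps which are good at different scales. Its proof combines the path construction of \cite{Ri} and \cite{K} with the standard rotation and infinite repetition arguments from $K$-theory.

\begin{lemma}\label{glue}
Let $1<q<\infty$ and $L\geq1$. Let $\Phi_k:A\to X$, $k\in\N$, be $(L,L4^{-k})$-equivalences between Banach spaces. Suppose that, for each $k$, an isomorphism $X\to\ell_q\oplus X^k$, of norm and inverse norm at most $L$, conjugates $\Phi_{k+1}\Phi_k^{-1}$ to a map of the form $g_k\oplus\Id$. Then $A\oplus\ell_q\sim X\oplus\ell_q$.
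\end{lemma}

\begin{proof}
Constants $C$ depend only on $L$ and $q$. Fix $k$, and let $W=\ell_q$ and $g=g_k$, which is a $(C,C4^{-k})$-equivalence of $W$. If $R_\theta$ is the rotation of $W\oplus W$ by the angle $\theta$, then
$$R_\theta(g\oplus\Id)R_{-\theta}(\Id\oplus g^{-1}),\qquad0\leq\theta\leq\pi/2,$$
joins $g\oplus g^{-1}$ to the identity. Identify $W\oplus\ell_q$ with $\ell_q(W)$, with $W$ as the first coordinate. Using this path on the pairs of coordinates $(1,2),(3,4),\ldots$, we join the identity to $g\oplus g^{-1}\oplus g\oplus\cdots$. Using the path for $g^{-1}$ on the pairs $(2,3),(4,5),\ldots$, we continue to $g\oplus\Id\oplus\Id\oplus\cdots$.

Transfer this path to $X\oplus\ell_q$ and compose it with $\Phi_k\oplus\Id$. We get homogeneous bijections $\Psi_t:A\oplus\ell_q\to X\oplus\ell_q$, for $t\in[k,k+1]$, which join $\Phi_k\oplus\Id$ to $\Phi_{k+1}\oplus\Id$. Each is a composition of a bounded number of linear maps and $\ell_q$-sums of $(C,C4^{-k})$-equivalences, and only the rotations depend on $t$. Therefore, for $s,t\in[k,k+1]$,
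\begin{equation}\label{path}
\|\Psi_t(x)-\Psi_s(y)\|\leq C\|x-y\|+(C|t-s|+\delta)\max\{\|x\|,\|y\|\},
\end{equation}
with $\delta=C4^{-k}$. By regularity, \eqref{path} also holds for every $\delta>0$, if $C$ is allowed to depend on $k$ and $\delta$. The same is true for the inverses. In particular, $C^{-1}\|x\|\leq\|\Psi_t(x)\|\leq C\|x\|$.

Let $\Psi_t=\Psi_1$ for $t<1$. Define $F(0)=0$ and
$$F(x)=\|x\|\frac{\Psi_t(x)}{\|\Psi_t(x)\|},\qquad\text{where }t=\log_2\|x\|.$$
This is a norm preserving bijection, and its inverse is given by the same formula with $\Psi_t^{-1}$. If $\|y\|\leq\|x\|/2$, then $\|F(x)-F(y)\|\leq3\|x-y\|$. If $\|x\|/2\leq\|y\|\leq\|x\|$, the corresponding parameters satisfy $|t-s|\leq1$ and $|t-s|\|x\|\leq C\|x-y\|$. So, for $\|x\|\geq1$, \eqref{path} gives
$$\|F(x)-F(y)\|\leq C\|x-y\|+C\|x\|^{-1}.$$
The second form of \eqref{path} shows that $F$ is uniformly continuous on bounded sets. Hence, $F$ is uniformly continuous. The same argument applies to $F^{-1}$.
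\end{proof}

\begin{prop}\label{homeo}
For every infinite $N\subset\N$, we have $Z_N\oplus\ell_p\sim\ell_p\oplus\ell_2$ and $Z_N^*\oplus\ell_{p'}\sim\ell_{p'}\oplus\ell_2$.
\end{prop}

\begin{proof}
In the first case, put $q=p$, $A=Z_N\oplus\mathcal H_p$, and $X=\mathcal E\oplus\mathcal H_2$. On the $k$-th block, define
$$\psi_k(f,h)=\big(f-\sigma_k(\Pi_kf)+\sigma_k(h),\ \Pi_kf\big).$$
In the second case, put $q=p'$, $A=Z_N^*\oplus\mathcal H_{p'}$, and $X=\mathcal E^*\oplus\mathcal H_2$, and define
$$\psi_k(f,h)=\big(f-\kappa_k(f)+h,\ \kappa_k(f)\big).$$
In both cases, $\psi_k$ is a continuous homogeneous involution. Use the subscripts $\leq k$ and $>k$ for the sums of the corresponding blocks. We claim that $\psi_{>k}=\oplus_{l>k}\psi_l$ is a $(C,C4^{-k})$-equivalence from $A_{>k}$ onto $X_{>k}$.

In the first case, $\oplus_{l>k}\sigma_l$ has type $(4,2\cdot4^{-k})$ from $\mathcal H_p$ to $\mathcal E$. The estimates in both directions follow from this, from $\|\cdot\|_{\mathcal H_p}\leq\|\cdot\|_{\mathcal H_2}$, and from the fact that $\Pi_l$ maps the first coordinate of $\psi_l(f,h)$ to $h$.

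In the second case, $Z_N^*=\mathcal E^*+\mathcal H_2$, with norm $\inf\max\{\|a\|_{\mathcal E^*},\|b\|_{\mathcal H_2}\}$ taken over the representations $f=a+b$. The map $\kappa=\oplus_{l>k}\kappa_l$ has type $(4,2\cdot4^{-k})$ from $\mathcal E^*$ to $\mathcal H_{p'}$, and $\mathcal H_{p'}$ maps contractively into both $\mathcal H_2$ and $\mathcal E^*$. If $f=a+b$, then
$$f-\kappa(f)=a-\kappa(a)\qquad\text{and}\qquad\kappa(f)=\kappa(a)+b.$$
Given $f$ and $f'$, choose almost optimal representations of $f'$ and $f-f'$, and add them to represent $f$. The estimate from $A_{>k}$ to $X_{>k}$ follows. In the other direction, $f-\kappa(f)\in\mathcal E^*$ and $h\in\mathcal H_2$ already give a representation of the first coordinate.

For regularity, split off a far tail, where the error is as small as we wish. The remaining blocks are finite dimensional. This proves the claim.

By Proposition \ref{complemented} and duality, $A$ and $X$ are isomorphic to complemented subspaces of $L_q$. So the identities of the finite dimensional spaces $A_{\leq k}$ and $X_{\leq k}$ factor uniformly through $L_q$. Hence, $A_{\leq k}\oplus\ell_q$ and $X_{\leq k}\oplus\ell_q$ are uniformly isomorphic to $\ell_q$. Choose linear isomorphisms $\Gamma_k$ from the former onto the latter, with uniformly bounded norms and inverse norms, and let
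$$\Phi_k=\Gamma_k\oplus\psi_{>k}:A\oplus\ell_q\to X\oplus\ell_q.$$
Then $\Phi_{k+1}\Phi_k^{-1}$ is the direct sum of a map of $X_{\leq k+1}\oplus\ell_q$ and the identity of $X_{>k+1}$. By Lemma \ref{glue}, $A\oplus\ell_q\sim X\oplus\ell_q$. Finally, $\mathcal H_q\oplus\ell_q\cong\ell_q$ and $X\oplus\ell_q\cong\ell_q\oplus\ell_2$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{family}]
Let $(N_\alpha)_{\alpha\in\R}$ be infinite subsets of $\N$ with pairwise finite intersections. For $p>2$, let $Y_\alpha=Z_{N_\alpha}\oplus\ell_p\oplus\ell_2$. Then (i), (ii) and (iii) follow from Propositions \ref{homeo}, \ref{complemented} and \ref{incomparable}, respectively. For the conjugate exponent, take the duals of these spaces. Item (i) is again given by Proposition \ref{homeo}. Items (ii) and (iii) follow by duality, as a reflexive space has a complemented copy of $\ell_2$ if and only if its dual does.
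\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pick $p\in\{p_1,\ldots,p_n\}\setminus\{2\}$, and let $(Y_\alpha)_{\alpha\in\R}$ be given by Theorem \ref{family}. As $X^{(j)}\sim X^{(j)}\oplus\ell_{p_j}$ for each $j$, we have
$$X\sim X\oplus\ell_p\oplus\ell_2\sim X\oplus Y_\alpha,$$
for all $\alpha$. Let $V$ be the sum of those $X^{(j)}$ which are not $\ell_2$. It is a finite sum of reflexive spaces not containing $\ell_2$, so it is reflexive and does not contain $\ell_2$. Also, $X\oplus Y_\alpha\cong V\oplus Y_\alpha$. By Theorem \ref{family}(iii), these spaces are pairwise non-isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
By duality, we may assume that $p>2$. By Theorem \ref{family}(iii), the spaces $Y_\alpha$ are pairwise non-isomorphic, and none of them is isomorphic to a complemented subspace of $\ell_p\oplus\ell_2$. None is isomorphic to $X_p$, since it would then contain complemented copies of the others. By the theorem of Johnson and Odell quoted in the introduction, none has an unconditional basis.
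\end{proof}

\begin{remark}
According to \cite{A}, Section 2, the conclusion of the Johnson--Odell theorem is obtained in \cite{AC} for spaces with a ``$p,2$ F.D.D.'' We have not been able to consult that paper or its definition of this term, and we use nothing from it. The norm of $Z_N$ is the sum of an $\ell_p$-sum of finite dimensional norms and an $\ell_2$-sum of Hilbertian seminorms. So Propositions \ref{complemented} and \ref{incomparable} show that a decomposition of this form alone does not imply that conclusion.
\end{remark}

Our results count the spaces uniformly homeomorphic to $\ell_p\oplus\ell_2$, but do not describe all of them. They also say nothing about the exponent $1$.

\begin{problem}
Let $p\in(1,\infty)\setminus\{2\}$. Which complemented subspaces of $X_p$ are uniformly homeomorphic to $\ell_p\oplus\ell_2$?
\end{problem}

\end{document}
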